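\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\kk}{\Bbbk}
\newcommand{\wti}{\widetilde}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\eul}{eul}
\DeclareMathOperator{\Aff}{Aff}

\title{Three-manifolds that embed in $\mathbb S^4$ but not minimally}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed hyperbolic $3$-manifolds that embed smoothly in the unit $4$-sphere $\mb S^4$ but are not diffeomorphic to any embedded minimal hypersurface. Thus Lawson's theorem, that every closed surface which embeds in $\mb S^3$ embeds minimally, has no analogue in $\mb S^4$. The same manifolds have no mean convex embedding for any metric of positive Ricci curvature. The obstruction is topological: in every embedding, the fundamental group of the $3$-manifold surjects onto that of neither complementary region. The proof uses twisted signatures and affine representations in characteristic two.
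\end{abstract}

\maketitle

\section{Introduction}

A basic problem about minimal hypersurfaces of round spheres is to decide which diffeomorphism types occur. In the lowest dimension the answer is complete. A closed surface embeds in $\mb S^3$ exactly when it is orientable, and Lawson \cite{La1} proved that every such surface embeds minimally. This paper concerns the same problem in $\mb S^4$.

For many years the only prime $3$-manifolds known to embed minimally in $\mb S^4$ were $S^3$, $S^1\times S^2$, $T^3$ and Cartan's hypersurface. In 1993 Hsiang asked for others (see \cite[Question 1.1]{W}). The list has recently grown. Kapouleas and Zou \cite{KZ} obtained connected sums of many copies of $S^1\times S^2$ by doubling the equator. Using the equivariant min-max theory of \cite{WWZ}, T.~Wang \cite{W} obtained $S^1\times\Sigma_g$ for every odd genus $g$, together with infinitely many non-trivial circle bundles and Seifert manifolds.

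In the other direction, as far as we know, the only way to exclude a $3$-manifold has been to show that it does not embed smoothly at all. Carlotto and Schulz \cite{CS} point out that no characterization of the possible types is available. The natural candidate is the one suggested by Lawson's theorem.

\begin{question}\label{Q}
Does every closed $3$-manifold that embeds smoothly in $S^4$ admit a minimal embedding into $\mb S^4$?
\end{question}

\subsection{Main results}
We answer Question \ref{Q} in the negative.

\begin{theorem}\label{main}
There are infinitely many pairwise non-diffeomorphic closed hyperbolic $3$-manifolds $M$ such that
\begin{itemize}
\item[(i)] $M$ embeds smoothly in $S^4$;
\item[(ii)] no embedded minimal hypersurface of $\mb S^4$ is diffeomorphic to $M$;
\item[(iii)] more generally, for every metric of positive Ricci curvature on $S^4$, the mean curvature of every embedding of $M$ takes both signs.
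\end{itemize}
\end{theorem}

The geometric input is a classical result of Lawson \cite[Theorem 1]{La2}, which extends work of Frankel \cite{Fr}: \emph{if a compact connected manifold $Z$ has positive Ricci curvature and its boundary has non-negative mean curvature, then $\partial Z$ is connected and $\pi_1(\partial Z)\to\pi_1(Z)$ is surjective.} In $\mb S^3$ this restricts only the isotopy class of a minimal surface. We show that in dimension four it restricts the manifold itself.

\begin{theorem}\label{top}
There are infinitely many pairwise non-diffeomorphic closed hyperbolic $3$-manifolds $M$ that embed smoothly in $S^4$ and have the following property. For every smooth embedding of $M$ into a smooth integral homology $4$-sphere, and for each of the two complementary regions $Z$, the homomorphism $\pi_1(M)\to\pi_1(Z)$ is not surjective.
\end{theorem}

Here a \emph{complementary region} is the closure of a component of the complement. Theorem \ref{top} has several further consequences.

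\begin{corollary}\label{cor}
Let $M$ be as in Theorem \ref{top}. Then
\begin{itemize}
\item[(i)] $M$ has no embedding of constant mean curvature in $\mb S^4$, and no embedding of positive mean curvature in $\mb R^4$;
\item[(ii)] $M$ does not bound a $2$-handlebody in $S^4$;
\item[(iii)] for every embedding of $M$ in $\mb R^4$ on which the height is a Morse function, the height has at least two local maxima.
\end{itemize}
\end{corollary}

\begin{remark}
Our examples have the integral cohomology ring of the connected sum of two copies of $S^1\times\Sigma_5$. We do not characterize the minimally embeddable $3$-manifolds. In particular, we do not know whether Theorem \ref{top} holds for some homology sphere, or whether any hyperbolic $3$-manifold embeds minimally in $\mb S^4$.
\end{remark}

The construction starts from a singular surface in $S^3$ with two triple circles. Its sheets meet along each circle with signs $+,-,+$, as in the dunce hat \cite{Ze}. Let $Q$ be a regular neighborhood of this surface and put $F=\partial Q$. Spinning gives an embedding of $F\times S^1$ in $S^4$ with $Q\times S^1$ as one region. For a character $\chi$ of $\pi_1(Q)$, the image of $H^1(Q;\chi)$ in $H^1(F;\chi)$ generally has half the dimension, but it is too large at certain special characters. Such a jump cannot occur for a region onto which the fundamental group surjects, because the representations that extend over such a region form a closed set.

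Of course $F\times S^1$ has other embeddings, in which nothing jumps. To exclude them we tie knots of large signature into a sum of two copies of $F\times S^1$, in a way that preserves embeddability (Section \ref{S:constr}). For an arbitrary embedding of the resulting manifold, we then determine
\begin{itemize}
\item[(1)] the first cohomology of both regions (Section \ref{S:coh});
\item[(2)] the twisted first cohomology of a region at generic characters, assuming surjectivity on $\pi_1$ (Section \ref{S:aff}).
\end{itemize}
These are close enough to those of the model to reproduce the jump.

\subsection{Embeddings of $3$-manifolds in $S^4$}
We refer to Budney--Burton \cite{BB} and Hillman \cite{Hi} for the embedding problem itself. Hillman \cite[\S2.7]{Hi} calls an embedding \emph{bi-epic} if $\pi_1(M)$ surjects onto the groups of both regions. Many standard embeddings are bi-epic, including those obtained by surgery on a link that is a union of two ribbon links. Individual embeddings that are not bi-epic are easily produced from $2$-knots; see Livingston \cite{Liv}. Agol and Freedman \cite[\S2]{AF} used such examples to find \emph{isotopy classes} of embeddings that need many local maxima. These results concern one embedding at a time. To our knowledge, it was not known that an embeddable $3$-manifold can fail to have a bi-epic embedding.

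Our use of signatures follows Casson and Gordon \cite{CG1,CG2}. They observed that twisted signatures obstruct arbitrary fillings for characters of prime power order, and give more when the fundamental group surjects. Gilmer and Livingston \cite{GL} applied these invariants to embeddings in $S^4$. Changing the invariants by inserting knot exteriors is a standard technique \cite{Lit,COT}. The passage to hyperbolic examples uses a theorem of Auckly, Kim, Melvin and Ruberman \cite{AKMR}. The new ingredients are the singular surface and the closedness argument.

\section{A singular surface in $S^3$ and its spin}\label{S:model}

In this section we describe the model embedding. Throughout the paper, manifolds and embeddings are smooth, and (co)homology has integer coefficients unless others are indicated.

\subsection{The singular surface}
Let $B\subset\mb R^3\subset S^3$ be the unit ball centered at $(0,0,2)$. Let $D_1$, $D_2$, $D_3$ be its lower hemisphere, its horizontal equatorial disk and its upper hemisphere, and let $C$ be their common boundary. Let $B',D_4,D_5,D_6,C'$ be the respective mirror images in the plane $\{x_3=0\}$. Choose five vertical segments, on distinct vertical lines, joining interior points of the pairs
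\[
(D_1,D_2),\quad (D_2,D_3),\quad (D_4,D_5),\quad (D_5,D_6),\quad (D_1,D_4).
\]
Along each segment, remove a small disk at both ends and insert a thin tube.

\begin{definition}
Let $\mathcal D$ be the resulting $2$-complex. Let $Q$ be a regular neighborhood of $\mathcal D$, and put $F=\partial Q$ and $Q^*=\overline{S^3\setminus Q}$. Cutting $\mathcal D$ along $C\cup C'$ gives a sphere $P$ with six holes. Let $c_1,\dots,c_4\subset P$ be the core circles of the first four tubes, and let $m=\mathcal D\cap\{x_3=0\}$ be the core circle of the last.
\end{definition}

Thus $Q$ is the union of $P\times[-1,1]$ and two solid tori. The surface $F$ is obtained from $P^\pm=P\times\{\pm1\}$ by gluing boundary circles in pairs. We take $P^+$ to be the side of $P$ that faces the interior of $B$ along $D_1$. A point or curve $c$ in $P$ has two lifts $c^\pm$ in $P^\pm$. The curves $c_1,\dots,c_4,m$ generate $H_1(P)$. Fix a base point $*\in m$.

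\begin{lemma}\label{L:model}
\begin{itemize}
\item[(i)] $Q^*$ is a handlebody of genus five.
\item[(ii)] The curves $m^+$ and $m^-$ bound disjoint disks in $Q^*$. One lift $c_i'$ of each $c_i$ bounds a disk in $Q^*$. We denote the other lift by $c_i''$.
\item[(iii)] There are generators $b_1,\dots,b_6$ of $\pi_1(P,*)$, parallel to the boundary circles, with the single relation
\begin{equation}\label{E:page}
b_1b_2^{-1}b_3=b_4b_5^{-1}b_6,
\end{equation}
both sides of which represent $m$. The fundamental groupoid of $F$ on $*^+,*^-$ is obtained from $\pi_1(P^+)$ and $\pi_1(P^-)$ by adding paths $e_1,\dots,e_6$ with the relations
\begin{equation}\label{E:glue}
e_1b_2^+e_1^{-1}=b_1^+,\qquad e_2b_3^-e_2^{-1}=b_2^-,\qquad e_3b_1^-e_3^{-1}=b_3^+,
\end{equation}
and the three relations obtained by raising all indices by $3$. Here $e_1,e_4$ are loops at $*^+$, $e_2,e_5$ are loops at $*^-$, and $e_3,e_6$ run from $*^+$ to $*^-$.
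\end{itemize}
\end{lemma}

\begin{proof}
The six disks divide $S^3$ into four half-balls and an exterior region. Drilling out the tubes turns each half-ball into a solid torus and the exterior into a ball. The interiors of the tubes are $1$-handles, and they connect every half-ball to the exterior. Hence $Q^*$ is a handlebody. Its genus is five because $F$ has Euler characteristic $-8$.

The inner lift of the core of each tube bounds a disk across the tube. The outer lift of $m$ bounds a disk in the sphere $\{x_3=0\}\cup\{\infty\}$. This proves (ii).

A tube joins the two sides that face the region in which it runs. So the $+$ side of $P$ is the upper side of $D_1$, the lower side of $D_2$ and the upper side of $D_3$, and the picture near $C'$ is the mirror image. It follows that an orientation of $P$ induces alternating orientations on $C$ from $D_1,D_2,D_3$. We may therefore choose $b_1,b_2,b_3$ parallel to a fixed orientation of $C$, and $b_4,b_5,b_6$ parallel to a fixed orientation of $C'$, so that \eqref{E:page} holds. The three sectors around $C$ glue the $+$ sides of $D_1$ and $D_2$, the $-$ sides of $D_2$ and $D_3$, and the $+$ side of $D_3$ to the $-$ side of $D_1$. Now (iii) is van Kampen's theorem.
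\end{proof}

In $H_1(F)$ we have $m^+=b_3^+=b_1^-=m^-$, and we write $m$ for this class. Define a $1$-cycle and a lattice by
\[
\gamma=e_1+e_2+e_3-e_4-e_5-e_6,\qquad
W=\{\psi\in H^1(F):\psi(c^+)=\psi(c^-)\text{ for all }c\in H_1(P)\}.
\]
By \eqref{E:page} and \eqref{E:glue}, a class $\psi\in W$ takes the value $\psi(m)$ on every $b_j^\pm$. Evaluation on $m,e_1,e_2,e_4,e_5,\gamma$ is then an isomorphism $W\cong\mb Z^6$.

\begin{lemma}\label{L:lattice}
Let $L\subset W$ be a primitive sublattice of rank five on which the cup product of $F$ vanishes. If $L$ contains a class $\psi_1$ with $\psi_1(m)=1$, then for some $\nu\in\mb Z$,
\begin{equation}\label{E:L}
L=\{\psi\in W:\psi(\gamma)=\nu\,\psi(m)\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $C_j$ be the gluing circle crossed by $e_j$, co-oriented by $e_j$. The circles $C_1,C_2,C_3$ lie on a torus around $C$ and are co-oriented in the same cyclic direction. So $\psi_1$ takes one value $\pm1$ on all three. The same holds for $C_4,C_5,C_6$, with the opposite sign, because $C_3+C_6$ bounds. A class $\psi\in W$ with $\psi(m)=0$ is Poincar\'e dual to $\sum_j\psi(e_j)C_j$. Hence $\langle\psi\smile\psi_1,[F]\rangle=\pm\psi(\gamma)$.

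Apply this to $\psi-\psi(m)\psi_1$ for $\psi\in L$. We obtain the inclusion $\subset$ in \eqref{E:L} with $\nu=\psi_1(\gamma)$. Equality follows from the rank and primitivity of $L$.
\end{proof}

\subsection{The model embedding}
Since $m^+$ is non-zero in $H_1(F)$, it belongs to a complete system of meridians $\alpha_1=m^+,\alpha_2,\dots,\alpha_5$ of $Q^*$. Choose a point $q\in F$ away from the curves $\alpha_i$, $c_i^\pm$, $m^\pm$. Choose a small open ball $O\subset Q^*$ close to $q$ that misses the disks bounded by $\alpha_i$, $c_i'$, $m^\pm$. Write
\[
S^4=\big((S^3\setminus O)\times S^1\big)\cup\big(\partial O\times D^2\big).
\]
Then $A=F\times S^1$ is a hypersurface of $S^4$. One of its regions is $X_A=Q\times S^1$, and we call the other $Y_A$.

Put $\alpha_0=\{q\}\times S^1$. A short arc from $q$ to $\partial O$, multiplied by $S^1$ and capped off in $\partial O\times D^2$, is a disk in $Y_A$ bounded by $\alpha_0$. Nearby points give disjoint disks, and these miss the chosen disks of $Q^*$ at every level $s\in S^1$. The classes $\alpha_0,\dots,\alpha_5$ are part of a basis of $H_1(A)\cong\mb Z^{11}$. We identify $H^1(F)$ with the classes in $H^1(A)$ that vanish on $\alpha_0$.

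Take a second copy of all these objects, marked with hats. Form the connected sum of the pairs $(S^4,A)$ and $(S^4,\hat A)$, away from the curves and disks above, \emph{with the sides exchanged}. This gives
\[
M_0=A\,\#\,\hat A\subset S^4,\qquad\text{with regions}\qquad X_0=X_A\,\natural\,\hat Y_A,\quad Y_0=Y_A\,\natural\,\hat X_A .
\]
The curves $\alpha_i$ bound disks in $Y_0$, and the curves $\hat\alpha_i$ bound disks in $X_0$.

\section{Notations for twisted signatures}\label{S:sig}

Here we recall the invariants that we need. Let $Y$ be a closed oriented $3$-manifold and $\phi:\pi_1(Y)\to U(n)$ a representation with finite image. The Atiyah--Patodi--Singer invariant $\rho(Y,\phi)\in\mb R$ is additive under disjoint unions and direct sums. It changes sign with the orientation, and it is unchanged by complex conjugation of $\phi$. If $Y=\partial Z$ and $\phi$ extends over $Z$, then \cite[Theorem 2.4]{APS}
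\begin{equation}\label{E:APS}
\rho(Y,\phi)=n\sign(Z)-\sign_\phi(Z),
\end{equation}
where $\sign_\phi$ is the signature of the intersection form on $H_2(Z;\phi)$. In particular, $\rho$ is additive under connected sums.

\begin{lemma}\label{L:zero}
Suppose that $\phi$ is a representation of $\pi_1(M_0)$ with finite image, and that on each of $\pi_1(A)$ and $\pi_1(\hat A)$ it either has abelian image or is trivial on the $S^1$ factor. Then $\rho(M_0,\phi)=0$.
\end{lemma}

\begin{proof}
It suffices to treat $F\times S^1$. Reflection of $S^1$ reverses the orientation and preserves every representation that is trivial on $S^1$. The product of this reflection with a hyperelliptic involution of $F$ reverses the orientation and takes every character to its complex conjugate. In both cases $\rho=-\rho$.
\end{proof}

For a knot $K\subset S^3$, let $E_K$ be its exterior, $S^3_0(K)$ its zero surgery, $\Delta_K$ its Alexander polynomial and $\sigma_K$ its Levine--Tristram signature function. The character of $S^3_0(K)$ that sends the meridian to a root of unity $\omega$ has $\rho$-invariant $\pm\sigma_K(\omega)$, where the sign depends only on conventions \cite{CG1,Lit}.

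Let $K_0$ be the twist knot $5_2$, with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&2\end{smallmatrix}\right)$. Then $\Delta_{K_0}(t)=2t^2-3t+2$. This polynomial has no root of unity as a root, and it is congruent to $t$ modulo $2$. With $\vartheta_0=\arccos(3/4)$, the function $\sigma=\sigma_{K_0}$ is given by
\begin{equation}\label{E:sigma}
\sigma(e^{i\vartheta})=0\quad\text{for }|\vartheta|<\vartheta_0,\qquad
\sigma(e^{i\vartheta})=2\quad\text{for }\vartheta_0<|\vartheta|\le\pi .
\end{equation}
For a loop $\eta$, let $\sigma_\phi(\eta)\in[0,2]$ be the average of $\sigma$ over the eigenvalues of $\phi(\eta)$.

Finally, $\kk$ denotes the algebraic closure of $\mb F_2$, and $\eul$ denotes the Euler characteristic.

\section{Construction of the $3$-manifolds}\label{S:constr}

In this section we modify $M_0$ inside $S^4$ along a family of $2$-spheres.

\subsection{Spheres crossing $M_0$}

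\begin{definition}
A \emph{chain} $(\eta_1,\dots,\eta_r)$ is an embedded $2$-sphere in $S^4$ that meets $M_0$ transversally in $r$ parallel circles $\eta_1,\dots,\eta_r$, in this order. Thus the circles cut the sphere into two disks and $r-1$ annuli.
\end{definition}

Put $w_i=[b_i,m]\in\pi_1(P)$, and let $\mathcal W$ be the set of ten elements $w_i$ and $w_iw_j$ with $i,j\in\{1,2,4,5\}$ and $i<j$. Each is a product of conjugates of $m^{\pm1}$.

\begin{lemma}\label{L:chains}
There are pairwise disjoint chains $\Sigma_1,\dots,\Sigma_J$ of the following forms:
\begin{itemize}
\item[(I)] $(\alpha_i,\ \alpha_i\hat\alpha_j,\ \hat\alpha_j)$ for all $0\le i,j\le5$;
\item[(II)] $(c_i',\ c_i'',\ (c_im)'',\ (c_im)')$ for all $1\le i\le4$;
\item[(III)] $(w^+,w^-)$ for all $w\in\mathcal W$;
\end{itemize}
together with the hatted versions of \textup{(II)} and \textup{(III)}. In \textup{(I)} and \textup{(II)} a product denotes an oriented band sum, and in \textup{(II)} the primes denote the same sides of $P$ as for $c_i$. In \textup{(III)} the circles lie in the indicated free homotopy classes.
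\end{lemma}

\begin{proof}
{\bf Step 1}. {\it Basic curves.}
In $A$ we use copies $\alpha_i\times\{s\}$ with $i\ge1$, pairs $m^\pm\times\{s\}$ and pairs $c_i^\pm\times\{s\}$, with a different level $s$ for each copy or pair. We also use copies $\{q'\}\times S^1$ of $\alpha_0$, with $q'$ near $q$. These curves are mutually disjoint. All of them except the copies of $c_i''$ bound mutually disjoint disks in $Y_A$. We use the corresponding curves in $\hat A$. When two copies of a curve are to be joined below, we take them adjacent, so that they cobound a thin annulus in $M_0$ missing the other basic curves.

{\bf Step 2}. {\it Band sums.}
Every circle in the statement will be a basic curve or a band sum of basic curves, and no basic curve is used twice. Bands follow arcs in a $3$-manifold. So they can be chosen in any prescribed homotopy classes, disjoint from one another and from the basic curves and thin annuli. In particular, each $w\in\mathcal W$ is represented by a band sum of copies of $m$.

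For (II) and (III) we choose the bands in $P\times S^1$ and lift them to both $P^\pm\times S^1$. These circles then come in pairs that cobound disjoint annuli $\kappa\times[-1,1]\subset X_A$. In a collar on either side of $M_0$, a band sum and its constituents cobound a planar surface that lies over these curves and bands.

{\bf Step 3}. {\it The spheres.}
For (III), take the annulus in $X_0$ between $w^+$ and $w^-$. Cap off each of $w^\pm$ in $Y_0$ by its planar surface and the disks of its constituents.

For (II), take the two annuli in $X_0$ over $c_i$ and $c_im$. Cap off $c_i'$ and $(c_im)'$ in $Y_0$ as before. To join $(c_im)''$ to $c_i''$ in $Y_0$, take the planar surface of the band sum and cap off its constituent copy of $m^\pm$. Then connect the other constituent to $c_i''$ by the thin annulus, pushed into the collar.

For (I), cap off $\alpha_i$ in $Y_0$ and $\hat\alpha_j$ in $X_0$. As in case (II), join $\alpha_i\hat\alpha_j$ to $\alpha_i$ by an annulus in $X_0$, using the disk of its hatted constituent. Join it to $\hat\alpha_j$ by an annulus in $Y_0$, using the disk of its other constituent.

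On each side of $M_0$, the different pieces lie over disjoint subsets of $M_0$ within the collar. Outside the collar they consist of the disjoint disks of Step 1 and the disjoint annuli of Step 2. So the spheres are embedded and disjoint.
\end{proof}

Write $\Sigma_j=(\eta_{j1},\dots,\eta_{jr_j})$. For a unitary representation $\phi$ of $\pi_1(M_0)$ with finite image, define
\[
d_j(\phi)=\sum_{i=1}^{r_j}(-1)^i\sigma_\phi(\eta_{ji}).
\]
Since $r_j\le4$, we have $|d_j(\phi)|\le4$.

\subsection{Tying knots along the spheres}

\begin{proposition}\label{P:M}
For every integer $N\ge1$ there are a closed hyperbolic $3$-manifold $M_N$ that embeds smoothly in $S^4$, a degree one map $f:M_N\to M_0$ and signs $\epsilon_j$ with the following properties.
\begin{itemize}
\item[(i)] The map $f$ induces isomorphisms on homology and cohomology with coefficients in $\mb Z$, in any unitary representation of $\pi_1(M_0)$ with finite image, and in any character $\pi_1(M_0)\to\kk^*$.
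\item[(ii)] For every $\phi:\pi_1(M_0)\to U(n)$ with finite image,
\[
\rho(M_N,f^*\phi)=\rho(M_0,\phi)+n\sum_{j=1}^J\epsilon_jN^jd_j(\phi).
\]
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1}. {\it The embedding.}
Let $K\subset S^3\subset S^4$ be a knot, framed by its Seifert framing and the normal of $S^3$. This framed circle is framed null-bordant. All circles in $S^4$ are isotopic, and the two framings of a circle are distinguished by their bordism class. So $K$ is isotopic to the standard framed circle. Its exterior in $S^4$ is therefore identified with $S^2\times D^2$, in such a way that the normal spheres are $S^2\times\{\mathrm{pt}\}$ and the framing curves are $\{\mathrm{pt}\}\times\partial D^2$. The $3$-spheres parallel and close to $S^3$ cut this exterior in parallel copies of $E_K$. Each copy has boundary $\eta\times\partial D^2$ for a circle of latitude $\eta\subset S^2$. Here $\eta$ is the meridian of $K$ and $\partial D^2$ is the longitude.

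Each $\Sigma_j$ has a tubular neighborhood $S^2\times D^2$ that meets $M_0$ in the solid tori $\eta_{ji}\times D^2$. Let $K_j$ be the connected sum of $N^j$ copies of $K_0$. Replace these solid tori by the parallel copies of $E_{K_j}$ just described. This produces a closed hypersurface $M'\subset S^4$. The co-orientations of $M_0$ at consecutive circles of $\Sigma_j$ are opposite. So the copies of $E_{K_j}$ appear in $M'$ with alternating orientations.

{\bf Step 2}. {\it Homology.}
There is a degree one map $E_K\to S^1\times D^2$ that is the identity on the boundary. Together these maps give a degree one map $f':M'\to M_0$. On infinite cyclic covers, the only relative homology of $E_K\to S^1\times D^2$ is the Alexander module, which has a square presentation matrix of determinant $\Delta_K$. Thus this map is an isomorphism on homology with local coefficients whenever $\Delta_K$, evaluated at the monodromy, is invertible. For $K=K_j$ this holds for all the coefficients in (i), by Section \ref{S:sig}. The Mayer--Vietoris sequence gives (i) for $f'$.

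{\bf Step 3}. {\it The $\rho$-invariants.}
We recall the standard argument (cf.\ \cite{Lit,COT}). To $M_0\times[0,1]$ attach one copy of $\pm S^3_0(K_j)\times[0,1]$ for each circle, by identifying $\eta_{ji}\times D^2\times\{1\}$ with the surgery solid torus at one end. This is a cobordism from the disjoint union of $M_0$ and the manifolds $\pm S^3_0(K_j)$ to $M'$. The representation $\phi$ extends over it, sending the meridian of each knot to $\phi(\eta_{ji})$.

The first homology of each solid torus injects into that of $S^3_0(K_j)$, with twisted or untwisted coefficients. So the second homology of the cobordism comes from its boundary, and both signatures vanish. Formula (ii) for $f'$ now follows from \eqref{E:APS}, from $\sigma_{K_j}=N^j\sigma$, and from the alternation of orientations.

{\bf Step 4}. {\it Hyperbolization.}
By the main theorem of \cite{AKMR}, every closed oriented $3$-manifold $M'$ is invertibly $\mb Z[\pi_1(M')]$-homology cobordant to a closed hyperbolic manifold $M_N$. This means that $M_N$ is a separating hypersurface of $M'\times[0,1]$, and that the part $V$ between $M'\times\{0\}$ and $M_N$ has the $\mb Z[\pi_1(M')]$-homology of each of its ends. In particular $M_N$ embeds in $S^4$.

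The projection $M_N\to M'$ has degree one. It is an isomorphism on homology and cohomology for all local coefficients from $M'$. It also preserves $\rho$-invariants, by \eqref{E:APS} applied to $V$. Let $f$ be its composition with $f'$.
\end{proof}

\section{Cohomology of the complementary regions}\label{S:coh}

From now on fix $N\ge30$, put $M=M_N$, and fix an \emph{arbitrary} embedding of $M$ into a homology $4$-sphere. We use $f$ to identify the (co)homology of $M$ with that of $M_0$, and to pull back representations.

Let $Z$ and $Z^*$ be the two regions. The Mayer--Vietoris sequence and duality give
\[
H^1(M)=H^1(Z)\oplus H^1(Z^*)\cong\mb Z^{22},\qquad b_2(Z)=b_1(Z^*),\qquad b_3(Z)=0 .
\]
They also show that $H_*(Z)$ is torsion free. Moreover $\sign(Z)=0$, since the intersection form of $Z$ vanishes.

\begin{lemma}\label{L:force}
Let $\phi:\pi_1(M_0)\to U(n)$ have finite image, and suppose that $f^*\phi$ extends over $Z$. Assume that
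\[
\rho(M_0,\phi)=0,\qquad \dim H_2(Z;\phi)\le23n,\qquad d_j(\phi)\in\mb Z\ \text{ for all }j .
\]
Then $d_j(\phi)=0$ for all $j$.
\end{lemma}

\begin{proof}
By \eqref{E:APS} and Proposition \ref{P:M}(ii), we have $|\sum_j\epsilon_jN^jd_j(\phi)|\le23$. If $l$ is the largest index with $d_l(\phi)\ne0$, then
\begin{equation}\label{E:lac}
\Big|\sum_j\epsilon_jN^jd_j(\phi)\Big|\ge N^l-4\sum_{j<l}N^j\ge N\Big(1-\frac4{N-1}\Big)>23 ,
\end{equation}
which is a contradiction.
\end{proof}

Let $\hat L\subset H^1(\hat A)$ be the rank five lattice of classes that vanish on $\hat\alpha_0,\dots,\hat\alpha_5$.

\begin{proposition}\label{P:H1}
After exchanging the roles of $A$ and $\hat A$ if necessary,
\[
H^1(Z)=\mb Z\theta\oplus L\oplus\hat L,
\]
where $\theta\in H^1(A)$ satisfies $\theta(\alpha_0)=1$, and $L\subset H^1(F)$ is a lattice of the form \eqref{E:L}. Moreover $\eul(Z)=1$.
\end{proposition}

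\begin{proof}
{\bf Step 1}. We claim that for every $\psi\in H^1(Z)$ and every chain $\Sigma_j$,
\begin{equation}\label{E:quad}
\sum_i(-1)^i\psi(\eta_{ji})^2=0 .
\end{equation}
Let $\zeta$ be a root of unity whose order is a power of $2$, and let $\phi$ be the character $\zeta^\psi$. The twisted chain complex of $Z$ is defined over $\mb Z[\zeta]$. Modulo a prime ideal containing $2$, it reduces to the untwisted complex over $\mb F_2$. Ranks can only drop under reduction, so $\dim H_2(Z;\phi)\le b_2(Z)\le22$. By Lemmas \ref{L:zero} and \ref{L:force}, $d_j(\phi)=0$.

Collecting the terms with the same value of $|\psi(\eta_{ji})|$, we write this as
\[
\sum_{l\ge1}a_l\,\sigma(\zeta^l)=0,
\]
with integers $a_l$ independent of $\zeta$. Suppose that $l$ is the largest index with $a_l\ne0$. We may take $\zeta=e^{i\vartheta}$ with $\vartheta$ slightly larger than $\vartheta_0/l$. By \eqref{E:sigma} the sum then equals $2a_l$, a contradiction. So all $a_l$ vanish, and \eqref{E:quad} follows. The same argument applies to $Z^*$.

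{\bf Step 2}. For the chains (I), equation \eqref{E:quad} reads $\psi(\alpha_i)\psi(\hat\alpha_j)=0$. A product of two non-zero linear forms is non-zero. So for each region, its first cohomology vanishes either on all $\alpha_i$ or on all $\hat\alpha_j$. The two regions cannot be of the same kind, since their cohomologies span $H^1(M)$. We may assume that $H^1(Z)$ vanishes on all $\hat\alpha_j$ and that $H^1(Z^*)$ vanishes on all $\alpha_i$. Then evaluation on $\alpha_0,\dots,\alpha_5$ maps $H^1(Z)$ onto $\mb Z^6$.

Let $\Pi$ be the projection of $H^1(Z)$ to $H^1(A)$, so that $H^1(Z)\subset\Pi\oplus\hat L$. Choose $\theta\in\Pi$ with $\theta(\alpha_0)=1$. Then $\Pi=\mb Z\theta\oplus L$ with $L=\Pi\cap H^1(F)$, and $L$ contains a class with value $1$ on $\alpha_1=m$.

The triple cup product of $M$ vanishes on $H^1(Z)$ because $M=\partial Z$. It vanishes on $\hat L$ because $\hat L\subset H^1(\hat F)$. Hence it vanishes on $\Pi$. For $\psi,\psi'\in L$ we have
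\[
\langle\theta\smile\psi\smile\psi',[A]\rangle=\pm\langle\psi\smile\psi',[F]\rangle .
\]
So $L$ is isotropic in $H^1(F)$ and has rank at most five. Thus $b_1(Z)\le11$, and by symmetry $b_1(Z^*)\le11$. Equality holds in both, which gives $\eul(Z)=1$. Since $H^1(Z)$ is a direct summand of $H^1(M)$, it equals $\Pi\oplus\hat L$, and $L$ is primitive of rank five.

{\bf Step 3}. For the chains (II), equation \eqref{E:quad} reads
\[
\psi(m)\big(\psi(c_i')-\psi(c_i'')\big)=0 .
\]
The first factor is a non-zero linear form on $L$, so the second vanishes on $L$. Since $c_1,\dots,c_4,m$ generate $H_1(P)$, we get $L\subset W$. Lemma \ref{L:lattice} completes the proof.
\end{proof}

\section{Affine representations and the proof of the main theorems}\label{S:aff}

In this section we assume that
\begin{equation}\label{E:epic}
\pi_1(M)\to\pi_1(Z)\quad\text{is surjective},
\end{equation}
and derive a contradiction. The chains are symmetric in $A$ and $\hat A$, so we may use the notation of Proposition \ref{P:H1}. By \eqref{E:epic} and duality, for any local coefficients on $Z$ over a field,
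\begin{equation}\label{E:conseq}
H^1(Z)\to H^1(M)\ \text{ is injective},\qquad H_3(Z)=H^3(Z)=0 .
\end{equation}

\subsection{Representations that extend}
Let $\mb T=L\otimes\kk^*$. This is a five-dimensional algebraic torus of characters $\chi:\pi_1(F)\to\kk^*$, with coordinates
\[
\mu=\chi(m),\qquad g_i=\chi(e_i)\quad(i=1,2,4,5).
\]
We pull back representations of $\pi_1(F)$ to $M_0$ by the map $M_0\to A\to F$. Every $\chi\in\mb T$ then extends over $Z$.

Let $\Aff(\kk)$ be the group of maps $z\mapsto az+b$ with $a\ne0$. A cocycle $\xi$ with coefficients in $\chi$ is the same as a representation into $\Aff(\kk)$ with linear part $\chi$, given by $z\mapsto\chi(g)z+\xi(g)$. We say that a cocycle on $F$ or on $M_0$ \emph{extends} if the pull-back of this representation to $M$ extends over $Z$. By \eqref{E:epic}, this happens exactly when the representation is trivial on the kernel of $\pi_1(M)\to\pi_1(Z)$. This gives the key principle:
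\begin{equation}\label{E:closed}
\begin{gathered}
\text{the cocycles that extend are defined by linear equations}\\
\text{whose coefficients are regular functions of }\chi\in\mb T.
\end{gathered}
\end{equation}
In particular, the pairs $(\chi,\xi)$ that extend form a Zariski closed set.

\begin{lemma}\label{L:second}
Let $\chi\in\mb T$ satisfy $\mu\ne1$, and let $\xi$ be a cocycle on $M_0$ with coefficients in $\chi$ that extends. Then
\begin{itemize}
\item[(i)] $\xi(\hat\alpha_j)=0$ for $0\le j\le5$;
\item[(ii)] for each $w\in\mathcal W$, $\xi(w^+)=0$ if and only if $\xi(w^-)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The image $\Gamma$ of $\pi_1(M_0)$ in $\Aff(\kk)$ is finite, since it is defined over a finite field. Let $\phi$ be the regular representation of $\Gamma$, of dimension $n=|\Gamma|$. We check the hypotheses of Lemma \ref{L:force}.

The image of $\alpha_0$ is a translation that commutes with an element of linear part $\mu\ne1$, so it is trivial. The image of $\pi_1(\hat A)$ consists of translations. Hence $\rho(M_0,\phi)=0$ by Lemma \ref{L:zero}.

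The group $\pi_1(M_0)$ has $22$ generators. So \eqref{E:conseq} and Proposition \ref{P:M}(i) give
\[
\dim H_2(Z;\phi)\le n\eul(Z)+\dim H_1(M;\phi)\le23n .
\]

The number $\sigma_\phi(\eta)$ depends only on the order of $\eta$ in $\Gamma$. If $\chi(\eta)\ne1$, this is the order of $\chi(\eta)$. If $\chi(\eta)=1$, the order is $1$ or $2$, and \eqref{E:sigma} gives
\[
\sigma_\phi(\eta)=0\ \text{ if }\xi(\eta)=0,\qquad \sigma_\phi(\eta)=1\ \text{ if }\xi(\eta)\ne0 .
\]
In every chain, the circles with $\chi\ne1$ occur in adjacent pairs with the same value of $\chi$. Indeed, $\chi$ is trivial on $\hat A$ and on commutators, and it agrees on the two lifts of any curve of $P$. These pairs cancel in $d_j(\phi)$, so $d_j(\phi)$ is an integer.

Thus all $d_j(\phi)$ vanish. The chains $(\alpha_1,\alpha_1\hat\alpha_j,\hat\alpha_j)$ give (i), because $\chi(\alpha_1)=\mu\ne1$. The chains (III) give (ii).
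\end{proof}

Let $V_\chi\subset H^1(F;\chi)$ be the subspace of classes that extend. For $\chi\ne1$, the space $H^1(F;\chi)$ has dimension $8$, and the cup product pairs it perfectly with $H^1(F;\chi^{-1})$.

\begin{lemma}\label{L:four}
For every $\chi\in\mb T\setminus\{1\}$, the spaces $V_\chi$ and $V_{\chi^{-1}}$ are orthogonal, and $\dim V_\chi=4$.
\end{lemma}

\begin{proof}
If $\xi\in V_\chi$ and $\xi'\in V_{\chi^{-1}}$, then $\theta\smile\xi\smile\xi'$ extends over $Z$. Therefore
\[
\langle\xi\smile\xi',[F]\rangle=\langle\theta\smile\xi\smile\xi',[M]\rangle=0 .
\]
This proves orthogonality, and it gives $\dim V_\chi+\dim V_{\chi^{-1}}\le8$.

Now suppose that $\mu\ne1$. Let $U_\chi$ be the image of $H^1(Z;\chi)$ in
\[
H^1(M;\chi)\cong H^1(M_0;\chi)=H^1(F;\chi)\oplus H^1(\hat A;\kk),
\]
which has dimension $19$. By \eqref{E:conseq} and $\eul(Z)=1$, we have $\dim H^2(Z;\chi)=1+\dim U_\chi$. The quotient $H^1(M;\chi)/U_\chi$ injects into $H^2(Z,M;\chi)$, which is dual to $H^2(Z;\chi^{-1})$. Hence
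\[
\dim U_\chi+\dim U_{\chi^{-1}}\ge18 .
\]
By Lemma \ref{L:second}(i), the projection of $U_\chi$ to $H^1(\hat A;\kk)$ has rank at most five. Its kernel is $V_\chi$. So $\dim V_\chi+\dim V_{\chi^{-1}}\ge8$ when $\mu\ne1$.

By \eqref{E:closed}, $\dim V_\chi$ is upper semicontinuous on the irreducible variety $\mb T\setminus\{1\}$. Its generic value is at least $4$ by the last inequality. Thus $\dim V_\chi\ge4$ for all $\chi\ne1$, and orthogonality gives equality.
\end{proof}

\subsection{Coordinates for the cocycles}
Extend each $\chi\in\mb T$ to the groupoid of Lemma \ref{L:model}(iii). Then every $b_j^\pm$ maps to $\mu$, and $e_j$ maps to some $g_j$. We take $g_3$ and $g_6$ to be Laurent monomials in the coordinates of $\mb T$. By \eqref{E:L}, the only condition on them is
\[
h=\mu^\nu h',\qquad\text{where}\quad h=g_1g_2g_3,\quad h'=g_4g_5g_6 .
\]
So we are free to multiply $g_3$ and $g_6$ by a common monomial. This corresponds to conjugating by a dilation at $*^-$.

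An affine representation of the groupoid with this linear part has the form
\[
b_j^\pm:\ z\mapsto\mu z+s_j^\pm,\qquad e_j:\ z\mapsto g_jz+\tau_j .
\]
Since $\kk$ has characteristic two, the relations \eqref{E:page} and \eqref{E:glue} become
\begin{equation}\label{E:cocycle}
\begin{gathered}
\textstyle\sum_js_j^+=\sum_js_j^-=0,\\
s_1^++g_1s_2^+=(1+\mu)\tau_1,\qquad s_2^-+g_2s_3^-=(1+\mu)\tau_2,\qquad s_3^++g_3s_1^-=(1+\mu)\tau_3,
\end{gathered}
\end{equation}
together with the last three equations with indices raised by $3$.

Let $\wti V_\chi$ be the space of solutions $(s^+,s^-,\tau)\in\kk^{18}$ that extend. It contains the coboundaries, which come from translations at the two base points. With $\mathbf 1=(1,\dots,1)$, the one at $*^+$ is
\begin{equation}\label{E:cob}
\big((1+\mu)\mathbf 1,\ 0,\ \tau^0\big),\qquad \tau^0=(1+g_1,\,0,\,1,\,1+g_4,\,0,\,1).
\end{equation}
For $\chi\ne1$ the coboundaries form a plane. So Lemma \ref{L:four} says that
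\begin{equation}\label{E:six}
\dim\wti V_\chi=6\qquad\text{for all }\chi\ne1 .
\end{equation}

\begin{lemma}\label{L:diag}
The monomials $g_3,g_6$ can be chosen so that, whenever $\mu\ne1$, the space $\wti V_\chi$ contains every solution of \eqref{E:cocycle} with $s^+=s^-$.
\end{lemma}

\begin{proof}
Suppose that $\mu\ne1$. Then $\tau$ is determined by $s^\pm$. Restriction to $P^+$ and $P^-$ identifies $H^1(F;\chi)$ with $E\oplus E$, where
\[
E=H^1(P;\chi)=\{s\in\kk^6:\textstyle\sum_js_j=0\}/\kk\mathbf 1 .
\]
The element $w_i^\pm=[b_i,m]^\pm$ acts as the translation by $(1+\mu)\ell_i(s^\pm)$, where $\ell_i(s)=s_i+s_1+s_2+s_3$. On $E$ we have
\[
\ell_1=s_2+s_3,\qquad \ell_2=s_1+s_3,\qquad \ell_4=s_5+s_6,\qquad \ell_5=s_4+s_6,
\]
and these forms are a basis of $E^*$.

By Lemma \ref{L:second}(ii), for each of the forms $\ell=\ell_i$ and $\ell=\ell_i+\ell_j$, the functionals $\ell(s^+)$ and $\ell(s^-)$ have the same kernel on $V_\chi$. So both projections $V_\chi\to E$ are injective. As $\dim V_\chi=4$, the space $V_\chi$ is the graph of an automorphism of $E$. All the forms $\ell_i$ and $\ell_i+\ell_j$ are eigenvectors of its transpose, so this automorphism is a scalar:
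\[
V_\chi=\{(\lambda(\chi)v,v):v\in E\},\qquad\lambda(\chi)\in\kk^* .
\]

By \eqref{E:closed} and Cramer's rule, $\lambda$ is a regular function on $\mb T\setminus\{\mu=1\}$. It has no zeros. Hence $\lambda$ is the product of a constant $\kappa$, a Laurent monomial and a power $(1+\mu)^l$ with $l\in\mb Z$.

The gluing circles are acyclic for $\chi$, since $\mu\ne1$. So the cup product pairing on $F$ is the sum of two copies of the perfect pairing on $P$. The orthogonality in Lemma \ref{L:four} therefore gives
\[
1=\lambda(\chi)\lambda(\chi^{-1})=\kappa^2\mu^{-l}(1+\mu)^{2l}.
\]
Thus $l=0$ and $\kappa=1$, and $\lambda$ is a monomial. Conjugating by the dilation $\lambda$ at $*^-$ multiplies $s^-$ by $\lambda$ and divides $g_3,g_6$ by $\lambda$. After this change $V_\chi$ is the diagonal.
\end{proof}

\subsection{Passing to the limit}

\begin{proposition}\label{P:contra}
Assumption \eqref{E:epic} is false.
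\end{proposition}

\begin{proof}
Choose $g_3,g_6$ as in Lemma \ref{L:diag}, and define $T:\kk^6\to\kk^6$ by
\[
Tx=(x_1+g_1x_2,\ x_2+g_2x_3,\ x_3+g_3x_1,\ x_4+g_4x_5,\ x_5+g_5x_6,\ x_6+g_6x_4).
\]
If $\sum_jx_j=0$, then $((1+\mu)x,(1+\mu)x,Tx)$ solves \eqref{E:cocycle}. It extends when $\mu\ne1$ by Lemma \ref{L:diag}, and hence also when $\mu=1$ by \eqref{E:closed}. Put $\mb T_1=\{\mu=1\}\subset\mb T$. Together with \eqref{E:cob}, we obtain for all $\chi\in\mb T_1$
\begin{equation}\label{E:limit}
(0,0,\tau^0)\in\wti V_\chi,\qquad (0,0,Tx)\in\wti V_\chi\ \text{ whenever }\textstyle\sum_jx_j=0 .
\end{equation}
On $\mb T_1$ we have $h=h'$. We distinguish two cases.

{\bf Case I}. {\it The monomial $h$ is not constant on $\mb T_1$.}

At points of $\mb T_1$ with $h\ne1$ the map $T$ is invertible. The solution of $Tx=\tau^0$ has
\[
x_1=\frac{1+g_1+g_1g_2}{1+h},\qquad x_3=1+g_3x_1,\qquad x_2=g_2x_3,
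\]
with the same formulas for raised indices. Substituting $g_3=h/(g_1g_2)$ and $g_6=h/(g_4g_5)$ gives
\[
(1+h)\sum_{j=1}^6x_j=a+h\bar a,\qquad a=g_1+g_2+g_1g_2+g_4+g_5+g_4g_5,
\]
where $\bar a$ is obtained from $a$ by inverting the variables. In $a$ the higher power of $g_1$ occurs in two terms, while in $h\bar a$ it occurs in four. So $a+h\bar a$ is a non-zero Laurent polynomial.

By \eqref{E:limit}, on a dense open subset of $\mb T_1$ the space $\wti V_\chi$ therefore contains $(0,0,\tau)$ for every $\tau\in\kk^6$. By \eqref{E:closed} the same holds at $\chi=1$. Taking $\tau=(0,0,1,0,0,0)$, we find a class in $H^1(F;\kk)$ that extends over $Z$, vanishes on $m$ and does not vanish on $\gamma$. But by Proposition \ref{P:H1}, the classes of $H^1(F;\kk)$ that extend are those of $L\otimes\kk$. This contradicts \eqref{E:L}.

{\bf Case II}. {\it Both $h$ and $h'$ are powers of $\mu$.}

Multiplying $e_3$ on the right by a power of $b_1^-$, and $e_6$ by a power of $b_4^-$, changes neither the relations \eqref{E:glue} nor the coordinates $s^\pm$. So we may assume that $h=h'=1$ on $\mb T$, and \eqref{E:limit} still holds. Now $T$ has rank four, and its kernel is spanned by
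\[
v=(g_1g_2,g_2,1,0,0,0),\qquad v'=(0,0,0,g_4g_5,g_5,1).
\]
The sums of the entries of $v$ and $v'$ are $p=1+g_2+g_1g_2$ and $p'=1+g_5+g_4g_5$.

Where $p\ne0$, any $x\in\kk^6$ can be corrected by a multiple of $v$ to have sum zero. So \eqref{E:limit} gives $(0,0,Tx)\in\wti V_\chi$ for \emph{all} $x\in\kk^6$. By \eqref{E:closed}, this holds at every point of $\mb T_1$.

Where $p=p'=0$, the vectors $(v,v,0)$ and $(v',v',0)$ solve \eqref{E:cocycle} for every $\mu$. They extend when $\mu\ne1$ by Lemma \ref{L:diag}, and hence also when $\mu=1$.

Choose $u\in\kk\setminus\mb F_4$, and let $\chi\in\mb T_1$ be the point
\[
g_1=g_4=u,\qquad g_2=g_5=(1+u)^{-1}.
\]
Then $\chi\ne1$ and $p=p'=0$. The linear form $\tau_1+g_1\tau_2+g_1g_2\tau_3$ vanishes on the image of $T$. Its value on $\tau^0$ is
\[
1+g_1+g_1g_2=g_1+g_2\ne0 .
\]
So $\wti V_\chi$ contains a five-dimensional space of solutions with $s^\pm=0$. It also contains $(v,v,0)$ and $(v',v',0)$. Hence $\dim\wti V_\chi\ge7$, which contradicts \eqref{E:six}.
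\end{proof}

\begin{remark}
Without \eqref{E:epic}, extending a representation requires choosing values on further generators, and these values may have poles as $\chi$ varies. This is how the region $Q\times S^1$ escapes the argument.
\end{remark}

\begin{proof}[Proof of Theorem \ref{top}]
By Proposition \ref{P:M}, each $M_N$ is hyperbolic and embeds smoothly in $S^4$. For $N\ge30$, Proposition \ref{P:contra} applies to either region of any embedding into a homology $4$-sphere.

It remains to distinguish infinitely many of these manifolds. The maximum of $|\rho(M_N,\phi)|$ over the finitely many characters $\phi$ with values in $\{\pm1\}$ is a diffeomorphism invariant. Choose such a character with $\phi(\alpha_0)=\phi(\hat\alpha_0)=-1$. The chain $(\alpha_0,\alpha_0\hat\alpha_0,\hat\alpha_0)$ then has $d_j(\phi)\ne0$. By Lemma \ref{L:zero}, Proposition \ref{P:M}(ii) and \eqref{E:lac}, the invariant tends to infinity with $N$.
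\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be as in Theorem \ref{top}, embedded in $S^4$ with a metric of positive Ricci curvature. If the mean curvature does not take both signs, then one of the two regions $Z$ has boundary of non-negative mean curvature. By Lawson's theorem \cite[Theorem 1]{La2}, the map $\pi_1(M)\to\pi_1(Z)$ is surjective. This contradicts Theorem \ref{top}. So (iii) holds, and (ii) is a special case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A hypersurface of positive mean curvature in $\mb R^4$, scaled down and mapped to $\mb S^4$ by stereographic projection, still has positive mean curvature. So (i) follows from Theorem \ref{main}(iii).

A $2$-handlebody is obtained from a collar of its boundary by adding handles of index at least two. So the fundamental group of its boundary surjects onto its own, and (ii) follows from Theorem \ref{top}.

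For (iii) we argue as in \cite[\S2]{AF}. The height gives a handle decomposition of the bounded region, with one $k$-handle for each critical point of index $k$ at which the region lies above $M$. At the global maximum the region lies below $M$. If there were no other local maximum, the region would be a $2$-handlebody, contrary to (ii).
\end{proof}

\end{document}
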